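\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\declaretheorem{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Interior points of weakly contracting self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Dar\'oczy and K\'atai, the attractor of the maps $\lambda z$ and $\lambda z+1$ contains a disc when $\lambda$ is nonreal and $|\lambda|$ is close to $1$. Hare and Sidorov extended this to affine maps of $\R^d$ with a common linear part. We solve the corresponding problem for arbitrary linear parts and arbitrary translations. Namely, a self-affine set has nonempty interior in its Zariski closure as soon as one of its maps has determinant close to $\pm1$. The threshold depends only on $d$ and, polynomially, on the smallest determinant. For self-similar sets we prove more: the attractor contains a homothetic copy of its convex hull, with a uniform ratio. Both results come from a covering theorem for matrix semigroups. The same theorem shows that a Zariski dense semigroup in a simple Lie group has a limit set with nonempty interior, provided that its generators are bounded and that it has a nontrivial element near the identity.
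\end{abstract}

\maketitle

\section{Introduction}
Let $f_i(x)=T_ix+v_i$, $1\le i\le N$, be invertible affine maps that contract some norm on $\R^d$. Their attractor \cite{Hut81} is the unique nonempty compact set $A$ such that
\[
A=f_1(A)\cup\dots\cup f_N(A).
\]
It is called a self-affine set, and a self-similar set when the $f_i$ are similarities. If all the $T_i$ are equal to one matrix $T$, then $A$ is the Minkowski sum $\sum_{k\ge0}T^k\{v_1,\dots,v_N\}$. In the spirit of the Shapley--Folkman theorem \cite{Sta69}, one expects such a sum to fill part of its convex hull when the summands decay slowly. Dar\'oczy and K\'atai \cite{DK88} confirmed this for multiplication by a nonreal number, and Dajani, Jiang, and Kempton \cite{DJK14} for diagonal $2\times2$ matrices. Hare and Sidorov \cite{HS15,HS16} proved in every dimension that $A$ has nonempty interior if $|\det T|\ge2^{-1/d}$ and $A$ is not contained in a hyperplane.

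The problem we address is whether weak contraction still forces interior points when the linear parts are different. Hare and Sidorov \cite[Theorem 5.1]{HS21} treated pairs of planar maps with commuting linear parts, by passing to two compositions that share a linear part. No such compositions exist when the $T_i$ generate a free semigroup. Vince \cite{Vin20} raised the question of a threshold for interior points in one-parameter families with arbitrary linear parts, and gave some sufficient conditions. Feng and Feng \cite{FF22} obtained interior points without commutativity, for almost all translations and under hypotheses that include $\|T_i\|<1/2$. To our knowledge, the problem was open even for two similarities of $\R^3$.

Different linear parts bring a new obstruction. For $1/2\le\lambda<1$, the attractor of
\begin{equation}\label{eq:parabola}
\begin{aligned}
f_1(x,y)&=(\lambda x,\lambda^2y),\\
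f_2(x,y)&=\bigl(\lambda x+1-\lambda,\ \lambda^2y+2\lambda(1-\lambda)x+(1-\lambda)^2\bigr)
\end{aligned}
\end{equation}
is an arc of the parabola $y=x^2$. We will see that polynomial equations are the only obstruction, and that a single weak contraction is enough. Throughout the paper, we write
\[
a:=\min_i|\det T_i|,\qquad b:=\max_i|\det T_i|.
\]

\subsection{Self-affine sets}
The Zariski closure of $A$ is the common zero set in $\R^d$ of the real polynomials that vanish on $A$. Our main result is the following.

\begin{restatable}{theorem}{SelfAffine}\label{thm:affine}
Let $A\subset\R^d$ be a self-affine set such that
\begin{equation}\tag{W}\label{eq:weak}
1-b\le(a/2)^{26(d+1)^{16}}.
\end{equation}
Then the Zariski closure $Z$ of $A$ is a connected analytic submanifold of $\R^d$, and $A$ is the closure of its interior relative to $Z$. Moreover, $A$ has nonempty interior in $\R^d$ if and only if no nonzero polynomial of degree at most $d$ vanishes on $A$.
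\end{restatable}

In particular, there is a constant $c_d<1$ such that the conclusion holds whenever $|\det T_i|\ge c_d$ for all $i$. Condition \eqref{eq:weak} does not involve the number of maps, and it does not deteriorate near a degenerate system such as \eqref{eq:parabola}. We make no attempt to optimize the exponent, and for a common linear part the constant of Hare and Sidorov is far better. However, a power of $a$ is unavoidable, since for two maps $A$ is a null set when $1-b>a$.

In the most studied situations, only linear equations have to be excluded.

\begin{restatable}{corollary}{Criteria}\label{cor:criteria}
Assume that \eqref{eq:weak} holds and that $A$ is not contained in a hyperplane. Then $A$ has nonempty interior in each of the following cases.
\begin{enumerate}
\item[(i)] The eigenvalues $\lambda_j$ of some $T_i$ satisfy $\max_j|\lambda_j|^2<\min_j|\lambda_j|$. This holds if one of the maps is a similarity.
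\item[(ii)] The $T_i$ have no common invariant subspace other than $\{0\}$ and $\R^d$.
\end{enumerate}
\end{restatable}

Recall that Falconer's affinity dimension \cite{Fal88}, when it is at least $d$, is the solution $s$ of $\sum_i|\det T_i|^{s/d}=1$. For two maps, the polynomial form of \eqref{eq:weak} yields a criterion in terms of this number alone.

\begin{restatable}{corollary}{TwoMaps}\label{cor:two}
For every $d$ there exists $s_d<\infty$ such that every pair of affine contractions of $\R^d$ with affinity dimension at least $s_d$ satisfies \eqref{eq:weak}. Its attractor therefore has nonempty interior in its Zariski closure, for every choice of translations.
\end{restatable}

\subsection{Self-similar sets}
For similarities, the attractor fills a definite part of its convex hull, however flat this convex hull may be.

\begin{restatable}{theorem}{SelfSimilar}\label{thm:similar}
For every $d$ there exists $C_d<\infty$ with the following property. If $A\subset\R^d$ is a self-similar set and $1-b\le(a/2)^{C_d}$, then $A$ contains a translate of $(a/2)^{C_d}\conv(A)$.
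\end{restatable}

Example \eqref{eq:parabola} shows that this fails for self-affine sets.

Following Vince \cite{Vin20}, let $g_1,\dots,g_N$ be similarities with ratios $r_i>0$, let $q_i\in\R^d$, and consider the family $F_t=\{tg_i+q_i:1\le i\le N\}$. It has an attractor $A_t$ for $0<t<t_0:=1/\max_ir_i$. We determine exactly when $A_t$ has interior points near $t_0$.

\begin{restatable}{corollary}{Families}\label{cor:vince}
There exists $\theta<1$, depending only on $d$ and $\min_ir_i/\max_ir_i$, such that for every $t\in(\theta t_0,t_0)$ the set $A_t$ has nonempty interior if and only if the maps of $F_t$ have no common invariant proper affine subspace.
\end{restatable}

We point out a disagreement with the literature. The summary in Section 3 of the arXiv version of \cite{Vin20} states that some nondegenerate similarity families have empty interior for all $t<t_0$. If nondegeneracy means that no $F_t$ has an invariant proper affine subspace, this is incompatible with Corollary \ref{cor:vince}. We have not traced the source of the discrepancy, and our proofs use nothing from \cite{Vin20}. Remark \ref{rem:example} checks the corollary by hand for a planar family.

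\subsection{Matrix semigroups}
For $S\subset\GL_n(\R)$, we denote by $S^+$ the set of nonempty products of elements of $S$. All our results are derived from the next theorem, in which $\|\cdot\|$ is the Euclidean operator norm.

\begin{restatable}{theorem}{Covering}\label{thm:covering}
Let $n\ge2$ and $K\ge2$, and let $S\subset\GL_n(\R)$ be a finite set with $\|s^{\pm1}\|\le K$ for all $s\in S$. Suppose that $e^X\in S^+$ for a real matrix $X$ with $0<\|X\|\le K^{-24n^{12}}$. Then
\[
\g:=\Span\{wXw^{-1}:w\in S^+\}
\]
is a Lie algebra normalized by $S$. Let $G$ be the corresponding connected subgroup, with its Lie group topology. There exist a compact neighborhood $U$ of $I$ in $G$, an element $h\in S^+$, and a finite set $\Sigma\subset S^+$ such that
\[
Uhs\subset\Sigma\cdot\Int(U)\qquad\text{for every }s\in S\cup\{I\}.
\]
\end{restatable}

The idea is to allow real exponents of $e^X$ in a suitable word $h$, so that the word sweeps out the set $Uh$. We then round the exponents to integers and move the rounding error to the right of the word, where it becomes an element of $U$. The difficulty is uniformity, because the conjugates of $X$ may be arbitrarily close to a proper subspace of $\g$. We therefore measure errors in a norm whose unit ball is a weighted convex hull built from these conjugates. A bound of Carath\'eodory type shows that words of bounded length already generate this ball.

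\subsection{Limit sets}
It follows from the Zassenhaus lemma \cite[Chapter VIII]{Rag72} that a Zariski dense subgroup of a simple Lie group cannot be discrete if its generators are close to the identity. Semigroups can be, as Remark \ref{rem:positive} shows. Nevertheless, their limit sets must be large.

Let $H\subset\GL_n(\R)$ be the group of real points of a connected algebraic group. Assume that $H$ is noncompact and that its Lie algebra $\mathfrak h$ is simple. Let $\mathcal F=H/P$ be its full flag variety, where $P$ is a minimal parabolic subgroup.

\begin{restatable}{theorem}{LimitSets}\label{thm:limit}
Let $K\ge2$, and let $S\subset H$ be a finite set that generates a Zariski dense subgroup, with $\|s^{\pm1}\|\le K$ for all $s\in S$. Suppose that $e^X\in S^+$ for some $X\in\mathfrak h$ with $0<\|X\|\le K^{-24n^{12}}$. Then every nonempty closed set $\Lambda\subset\mathcal F$ with $S\Lambda\subset\Lambda$ has nonempty interior. In particular, this holds for the limit set of $S^+$.
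\end{restatable}

\subsection{Related research}
Further results on interior points for a common linear part are due to Shmerkin \cite{Shm06} and Baker \cite{Bak17}. Feng and K\"aenm\"aki \cite{FK18} characterized the analytic curves that contain nontrivial self-affine sets; the moment curves, and in particular \eqref{eq:parabola}, are known examples. Cheong, Pham, and Shen \cite{CPS26} recently proved that a compact set has nonempty interior if its similarity self-embeddings form a set of Hausdorff dimension larger than $d(d-1)/2+1$.

Several of our tools are borrowed. Deducing interior points from a covering relation is standard in the theory of blenders \cite{NP12,BCP16}. Building a word whose derivative gains one dimension at each step is Krener's method in control theory \cite{Kre74}. Benoist \cite[Section 7.1]{Ben97} used a similar argument for semigroups that contain curves, and remarked that a closed, nondiscrete, Zariski dense semigroup in a simple Lie group has nonempty interior. This is the closest statement to Theorem \ref{thm:limit} that we know; see also \cite{BG03} for groups. Rescaling by the generating vector fields to obtain uniform estimates goes back to Nagel, Stein, and Wainger \cite{NSW85}. Lemma \ref{lem:bochi} below is a version of an inequality of Bochi \cite{Boc03}.

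\section{Preliminaries}
We denote by $|\cdot|$ the Euclidean norm, by $B_2^d$ its unit ball, and by $|\cdot|_1$ the $\ell_1$-norm. We write $\Ad(g)W=gWg^{-1}$ and $\ad(Y)W=YW-WY$. An affine map $g(x)=T_gx+v$ and an affine vector field $W(x)=Jx+u$ on $\R^d$ are identified with the matrices
\[
g=\begin{pmatrix}T_g&v\\0&1\end{pmatrix},\qquad W=\begin{pmatrix}J&u\\0&0\end{pmatrix}
\]
of size $d+1$. Then $\det g=\det T_g$, the flow of $W$ is $e^{tW}$, and
\begin{equation}\label{eq:push}
(\Ad(g)W)(gx)=T_gW(x).
\end{equation}
We first recall how to compare a set with the attractor.

\begin{lemma}\label{lem:compare}
If $V$ is nonempty and closed, and $f_i(V)\subset V$ for all $i$, then $A\subset V$. If $E$ is bounded and $E\subset\bigcup_{g\in\Sigma}g(E)$, where $\Sigma\subset\{f_1,\dots,f_N\}^+$, then $E\subset A$.
\end{lemma}
\begin{proof}
Use a norm that all the $f_i$ contract by a factor $c<1$. Each of the finite numbers $\sup_{x\in A}\dist(x,V)$ and $\sup_{x\in E}\dist(x,A)$ is at most $c$ times itself.
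\end{proof}

The remaining lemmas of this section concern operators on a real vector space of dimension $m\ge1$. We include a proof of Bochi's inequality in order to have an explicit constant.

\begin{lemma}\label{lem:bochi}
Let $|\cdot|$ and $|\cdot|'$ be two Euclidean norms, and let $0<\alpha\le\beta$. If the operators $T^{(1)},\dots,T^{(m)}$ have norm at most $\alpha$ for $|\cdot|$ and at most $\beta$ for $|\cdot|'$, then their product has norm at most $m^m\alpha\beta^{m-1}$ for $|\cdot|'$.
\end{lemma}
\begin{proof}
Take a basis $(e_i)$ that is orthonormal for $|\cdot|'$ and orthogonal for $|\cdot|$. In this basis,
\[
|T^{(k)}_{ij}|\le\beta,\qquad|T^{(k)}_{ij}|\le\alpha|e_j|/|e_i|.
\]
An entry of the product is a sum of $m^{m-1}$ terms $T^{(1)}_{i_0i_1}\cdots T^{(m)}_{i_{m-1}i_m}$. In each term, $i_k=i_l$ for some $k<l$. We use the second bound for the $l-k$ factors between these two indices, where the ratios cancel, and the first bound for the others. The term is at most $\alpha^{l-k}\beta^{m-l+k}\le\alpha\beta^{m-1}$ in absolute value. Finally, the norm of a matrix is at most $m$ times its largest entry in absolute value.
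\end{proof}

If $\mathcal T$ is a set of operators and $w$ is a possibly empty word in $\mathcal T$, we write $|w|$ for its length, and we also write $w$ for the product of its letters.

\begin{lemma}\label{lem:adapted}
Let $\mathcal T$ be a finite set of operators of norm at most $\alpha$ on a Euclidean space, and let $y$ be a vector such that the vectors $wy$ span the space. Let $R\ge2m^{3m/2}\alpha>0$. Then there is a norm $\|\cdot\|_*$ such that $\|y\|_*\le1$, $\|T\|_*\le R$ for all $T\in\mathcal T$, and every linear functional $\ell$ satisfies
\[
\|\ell\|_*=\max_{|w|<m}R^{-|w|}|\ell(wy)|.
\]
\end{lemma}
\begin{proof}
The closed convex hull of the vectors $\pm R^{-|w|}wy$, over all words $w$, is a symmetric convex body. Let $\|\cdot\|_*$ be the norm that it defines. The first two properties are immediate, and the third holds with a supremum over all words.

By John's theorem, there is a Euclidean norm with $|\cdot|'\le\|\cdot\|_*\le\sqrt m\,|\cdot|'$. Lemma \ref{lem:bochi} with $\beta=\sqrt mR$ shows that every word $u$ of length $m$ satisfies
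\[
\|u\|_*\le\sqrt m\cdot m^m\alpha(\sqrt mR)^{m-1}=m^{3m/2}\alpha R^{m-1}\le R^m/2.
\]
If $|w|\ge m$, we write $w=uw'$ with $|u|=m$ and obtain $\|R^{-|w|}wy\|_*\le1/2$. Such words contribute at most $\|\ell\|_*/2$ to the supremum, so they can be discarded.
\end{proof}

\begin{lemma}\label{lem:inverse}
Let $\alpha,\beta\ge1$. If an operator $T$ on a normed space has norm at most $\beta$, and its eigenvalues have modulus at least $1/\alpha$, then $T^{-1}$ has norm at most $(2\alpha\beta)^m$.
\end{lemma}
\begin{proof}
The Cayley--Hamilton theorem gives $T^{-1}=\sum_{k=1}^m(-1)^{k-1}c_kT^{k-1}$, where $c_k$ is the $k$th elementary symmetric function of the eigenvalues of $T^{-1}$. It remains to use $|c_k|\le\binom mk\alpha^k$.
\end{proof}

\section{Covering in matrix semigroups}\label{sec:covering}
In this section, we work under the hypotheses of Theorem \ref{thm:covering}. Set
\[
D=n^2,\qquad R=K^{D^2},\qquad L=R^{2D^3},\qquad M=L^{3D}=K^{6D^6}.
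\]
Since $D\ge4$, we have $D\le2^{D/2}$, and hence
\begin{equation}\label{eq:constants}
R\ge2D^{3D/2}K^2,\qquad L\ge2R\ge8^D\ge8D,\qquad M\ge L^{12}.
\end{equation}
Let $\eta=\|X\|$ and $Y=X/\eta$. The hypothesis on $X$ says that $\eta\le M^{-4}$. Choose an integer multiple $\tau$ of $\eta$ such that
\[
\frac1{4R}\le\tau\le\frac1{2R},
\]
and put $\sigma=e^{\tau Y}\in S^+$ and $m=\dim\g$. Taking $w=e^X$ in the definition of $\g$, we see that $Y\in\g$. Thus $1\le m\le D$.

\subsection{A norm on the Lie algebra}
\begin{lemma}\label{lem:norm}
The space $\g$ is a Lie algebra normalized by $S$. It has a norm $\|\cdot\|_*$ with the following properties.
\begin{enumerate}
\item[(a)] $\|Y\|_*\le1$, $\|\ad(Y)\|_*\le2R$, and $\|\Ad(s)^{\pm1}\|_*\le R^{2D}$ for $s\in S\cup\{\sigma\}$.
\item[(b)] For every linear functional $\ell$ on $\g$, there is a possibly empty product $u$ of fewer than $m$ elements of $S\cup\{\sigma\}$ such that $|\ell(\Ad(u)Y)|\ge\|\ell\|_*/R$.
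\end{enumerate}
\end{lemma}
\begin{proof}
For $w\in S^+$, the operator $\Ad(w)$ maps $\g$ into itself, hence onto itself. So $\g$ is invariant under $\Delta:=(\Ad(\sigma)-I)/\tau$. Equip the space of matrices with the Hilbert--Schmidt norm. Then $\ad(Y)$ has norm at most $2$, $\Delta$ has norm at most $(e^{2\tau}-1)/\tau\le K^2$, and $\Ad(s)^{\pm1}$ has norm at most $K^2$ for $s\in S$. Since $\Ad(\sigma)=e^{\tau\ad(Y)}$ and $2\tau<\log2$, we have
\begin{equation}\label{eq:log}
\ad(Y)=\frac1\tau\log(I+\tau\Delta)=\sum_{k\ge1}\frac{(-\tau)^{k-1}}k\Delta^k.
\end{equation}
Thus $\g$ is invariant under $\ad(Y)$, and also under
\[
\ad(\Ad(w)Y)=\Ad(w)\ad(Y)\Ad(w)^{-1},\qquad w\in S^+.
\]
This proves that $\g$ is a Lie algebra.

By \eqref{eq:constants}, we may apply Lemma \ref{lem:adapted} on $\g$, with $\mathcal T=\{\Ad(s):s\in S\}\cup\{\Delta\}$, $y=Y$, and $\alpha=K^2$. As $\tau R\le1/2$, formula \eqref{eq:log} gives $\|\ad(Y)\|_*\le2R$, and therefore $\|\Ad(\sigma)^{\pm1}\|_*\le e$. For $s\in S$, Lemma \ref{lem:inverse} gives $\|\Ad(s)^{-1}\|_*\le(2K^2R)^m\le R^{2D}$. This proves (a).

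For (b), choose a word $w$ in $\mathcal T$ with $|w|<m$ and $\|\ell\|_*=R^{-|w|}|\ell(wY)|$. Expand each factor $\Delta/R=(\Ad(\sigma)-I)/(\tau R)$. This expresses $R^{-|w|}w$ as a linear combination of operators $\Ad(u)$, with $u$ as in the statement. The absolute values of the coefficients add up to at most $8^m\le R$, so one of these $u$ has the required property.
\end{proof}

Next, we find a well-conditioned basis of $\g$ along the prefixes of a single word.

\begin{lemma}\label{lem:frame}
There exist $u_1,\dots,u_m\in S^+\cup\{I\}$ such that the elements
\[
h_j=u_1\sigma u_2\sigma\cdots u_j\sigma,\qquad Y_j=\Ad(h_j)Y
\]
satisfy $\|\Ad(h_j)^{\pm1}\|_*\le L$ for $1\le j\le m$, and
\begin{equation}\label{eq:frame}
|c|_1\le M\Bigl\|\sum_{j=1}^mc_jY_j\Bigr\|_*\qquad\text{for all }c\in\R^m.
\end{equation}
\end{lemma}
\begin{proof}
Each $u_j$ will be given by Lemma \ref{lem:norm}(b). Thus $h_j$ will be a product of at most $jm\le D^2$ elements of $S\cup\{\sigma\}$. With $h_0=I$, Lemma \ref{lem:norm}(a) then gives
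\[
\|\Ad(h_j)^{\pm1}\|_*\le L,\qquad\|\Ad(h_{j-1})^{-1}\|_*\le L/R,\qquad\|Y_j\|_*\le L.
\]
Suppose that $u_1,\dots,u_{j-1}$ have been chosen, where $j\le m$. Take a functional $\ell_j$ of norm one that vanishes on $Y_1,\dots,Y_{j-1}$. The functional $\ell_j\circ\Ad(h_{j-1})$ has norm at least $R/L$. Let $u_j$ be the element that Lemma \ref{lem:norm}(b) associates with it. Since $\sigma$ commutes with $Y$, we get $|\ell_j(Y_j)|\ge1/L$.

Let $W=\sum_jc_jY_j$. Applying $\ell_j$ to $W$ yields
\[
|c_j|\le L\|W\|_*+L^2\sum_{i>j}|c_i|.
\]
The sums $x_j=\sum_{i\ge j}|c_i|$ therefore satisfy $x_j\le L\|W\|_*+(1+L^2)x_{j+1}$, with $x_{m+1}=0$. It follows that $x_1\le(1+L^2)^m\|W\|_*\le M\|W\|_*$.
\end{proof}

\subsection{Rounding the exponents}
Define
\[
\Psi(t)=e^{t_1Y_1}\cdots e^{t_mY_m},\qquad Q=\{t\in\R^m:|t|_1\le M^{-2}\},
\]
and put $U=\Psi(Q)$ and $h=h_m$. Since $e^{t_jY_j}=h_je^{t_jY}h_j^{-1}$, we have
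\begin{equation}\label{eq:word}
\Psi(t)h=u_1e^{(\tau+t_1)Y}u_2e^{(\tau+t_2)Y}\cdots u_me^{(\tau+t_m)Y}.
\end{equation}

\begin{lemma}\label{lem:lift}
The set $U$ is a compact neighborhood of $I$ in $G$. Let $\gamma:[0,1]\to\GL_n(\R)$ be a smooth curve with $\gamma(0)=I$, such that $\xi=\gamma^{-1}\gamma'$ takes values in $\g$ and $\|\xi\|_*\le M^{-3}/4$. Then $\gamma(1)\in\Int(U)$. In particular, $e^W\in U$ whenever $W\in\g$ and $\|W\|_*\le M^{-4}$.
\end{lemma}
\begin{proof}
For $t\in Q$, consider the linear map $\omega_t:\R^m\to\g$ given by
\[
\omega_t(c)=\Psi(t)^{-1}d\Psi_t(c)=\sum_{j=1}^mc_j\,e^{-t_m\ad(Y_m)}\cdots e^{-t_{j+1}\ad(Y_{j+1})}Y_j.
\]
We have $\|\ad(Y_j)\|_*\le2RL^2\le L^3$, so that
\[
\|\omega_t(c)-\omega_0(c)\|_*\le\bigl(e^{L^3M^{-2}}-1\bigr)L|c|_1\le2L^4M^{-2}|c|_1\le\frac{|c|_1}{2M}.
\]
Together with \eqref{eq:frame}, this gives
\begin{equation}\label{eq:omega}
\frac{|c|_1}{2M}\le\|\omega_t(c)\|_*\le2L|c|_1.
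\end{equation}
Hence $\omega_t$ is an isomorphism, and $\Psi(\Int(Q))$ is open in $G$. This proves the first assertion.

Now solve the equation $z'=\omega_z^{-1}(\xi)$ with $z(0)=0$. As long as $z$ is in $Q$, \eqref{eq:omega} gives $|z'|_1\le M^{-2}/2$. The solution therefore exists on $[0,1]$ and stays in $\frac12Q$. Both $\gamma$ and $\Psi\circ z$ solve the linear equation $\phi'=\phi\xi$ with $\phi(0)=I$. Thus $\gamma(1)=\Psi(z(1))\in\Int(U)$. For the last assertion, take $\gamma(\theta)=e^{\theta W}$.
\end{proof}

\Covering*
\begin{proof}
In view of Lemmas \ref{lem:norm} and \ref{lem:lift}, only the inclusion remains to be proved. Let
\[
\Sigma=\{\Psi(k)hs:k\in Q\cap\eta\mathbb Z^m,\ s\in S\cup\{I\}\}.
\]
For such $k$, each $\tau+k_j$ is a positive integer multiple of $\eta$. So \eqref{eq:word} shows that $\Sigma\subset S^+$.

Fix $t\in Q$ and $s\in S\cup\{I\}$, and put $g=hs$. Round each coordinate of $t$ toward zero to a multiple of $\eta$. This gives $k\in Q\cap\eta\mathbb Z^m$ with $|t-k|_1\le D\eta$. The curve
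\[
\gamma(\theta)=g^{-1}\Psi(k)^{-1}\Psi(k+\theta(t-k))\,g,\qquad0\le\theta\le1,
\]
starts at $I$, and $\gamma^{-1}\gamma'=\Ad(g)^{-1}\omega_{k+\theta(t-k)}(t-k)$ belongs to $\g$. By \eqref{eq:omega} and \eqref{eq:constants},
\[
\|\gamma^{-1}\gamma'\|_*\le L^2\cdot2L\cdot D\eta\le2DL^3M^{-4}\le M^{-3}/4.
\]
Lemma \ref{lem:lift} gives $\gamma(1)\in\Int(U)$, and hence $\Psi(t)g=\Psi(k)g\,\gamma(1)\in\Sigma\cdot\Int(U)$.
\end{proof}

\section{Self-affine sets}\label{sec:affine}
\subsection{Normalization}
Theorems \ref{thm:affine} and \ref{thm:similar} are trivial when $A$ is a point. Otherwise, we may restrict the maps to the affine hull of $A$, which they preserve. This does not decrease $a$ or $b$, because all eigenvalues have modulus less than $1$. So the hypotheses persist, provided that the constants $C_d$ are chosen nondecreasing in $d$. The conclusions in the affine hull imply those in $\R^d$.

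We therefore assume that $A$ is not contained in a hyperplane. By John's theorem, we can choose affine coordinates in which
\begin{equation}\label{eq:john}
B_2^d\subset\conv(A)\subset dB_2^d.
\end{equation}
Put $n=d+1$. Let $f$ be one of the maps with $|\det f|=b$, and let $p_0\in A$ be its fixed point.

\begin{lemma}\label{lem:power}
Let $0<\alpha\le a$ and $K=(2n)^n/\alpha$, and let $S$ be the finite set of those $s\in\{f_1,\dots,f_N\}^+$ with $|\det s|\ge\alpha$. Then $\|s^{\pm1}\|\le K$ for all $s\in S$. If moreover $1-b\le K^{-26n^{14}}$, then a positive power of $f$ is equal to $e^X$, where $X$ is an affine vector field with
\[
X(p_0)=0,\qquad\|X\|\le K^{-24n^{12}},\qquad\tr X\le-K^{-26n^{14}}.
\]
\end{lemma}
\begin{proof}
Every composition $g$ of the $f_i$ maps $\conv(A)$ into itself. By \eqref{eq:john}, we have $\|T_g\|\le d$ and $|g(0)|\le d$. Hence
\[
\|g\|\le2n,\qquad\|g^{-1}\|\le(2n)^{n-1}/|\det g|,
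\]
which proves the first assertion.

Put $\varepsilon=1-b$ and $\eta_0=K^{-24n^{12}}$. Cut each side of the cube $[-2n,2n]^{n\times n}$ into $\lceil8n^2K/\eta_0\rceil\le K^{25n^{12}}$ equal parts. This produces at most $C:=K^{25n^{14}}$ cells, each of diameter at most $\eta_0/(2K)$ in the operator norm. Consider the integers $0\le j\le1/(2\varepsilon)$. For at least $1/(2\varepsilon C)\ge2$ of them, the powers $f^j$ lie in one cell. Let $j$ and $j+q$ be the first and the last of these, so that $q\ge1/(4\varepsilon C)$.

Since $|\det f^j|\ge1/2$, we have $\|f^{-j}\|\le K$, and thus $\|f^q-I\|\le\eta_0/2$. Define $X=\log f^q$ by the power series in $f^q-I$. Then $\|X\|\le\eta_0$, and $X$ is an affine vector field vanishing at $p_0$, because $f^q-I$ is one. Finally,
\[
\tr X=q\log(1-\varepsilon)\le-\frac1{4C}\le-K^{-26n^{14}}.\qedhere
\]
\end{proof}

In the situation of Lemma \ref{lem:power}, Theorem \ref{thm:covering} applies. It gives a Lie algebra $\g$ of affine vector fields that is normalized by all the $f_i$. Let $p\in A$ be the fixed point of the contraction $h$. The compact set $Up$ satisfies $Up=Uhp\subset\Sigma\,Up$, so Lemma \ref{lem:compare} yields
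\begin{equation}\label{eq:piece}
Up\subset A.
\end{equation}

\subsection{The Zariski closure}
By \eqref{eq:piece}, the attractor contains a piece of a $G$-orbit. The next lemma will show that this orbit is algebraic and contains all of $A$. We write $\g(x)=\{W(x):W\in\g\}$.

\begin{lemma}\label{lem:orbit}
Let $\g$ be a Lie algebra of affine vector fields, with connected group $G$. Suppose that $X\in\g$ and that $e^{tX}x\to p_0$ as $t\to\infty$, for every $x\in\R^d$. Set
\[
r=\dim\g(p_0),\qquad V=\{x\in\R^d:\dim\g(x)\le r\}.
\]
Then $V=Gp_0$, and $V$ is a connected analytic submanifold of dimension $r$. It is preserved by every invertible affine map that normalizes $\g$. For each $x\in V$, the map $g\mapsto gx$ from $G$ to $V$ is open.
\end{lemma}
\begin{proof}
By \eqref{eq:push}, the function $\dim\g(x)$ is invariant under the normalizer of $\g$, which contains $G$. This function is lower semicontinuous, so letting $t\to\infty$ in $e^{tX}x$ shows that it is at least $r$ everywhere. It is therefore equal to $r$ on $V$.

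Choose $W_1,\dots,W_r\in\g$ whose values at $p_0$ form a basis of $\g(p_0)$, and a complement $E$ of $\g(p_0)$ in $\R^d$. The map
\[
\Theta(s,y)=e^{s_1W_1}\cdots e^{s_rW_r}(p_0+y),\qquad s\in\R^r,\ y\in E,
\]
defines analytic coordinates $(s,y)$ on a neighborhood $O$ of $p_0$. The $r$ independent vectors $\partial\Theta/\partial s_i$ belong to $\g(\Theta(s,y))$. Consequently, at each $x\in V\cap O$ they span $\g(x)$, and $dy$ vanishes on $\g(x)$.

Take a neighborhood $O'$ of $p_0$ such that $e^{tX}O'\subset O$ for all $t\ge0$. If $x\in V\cap O'$, then $y(e^{tX}x)$ is constant for $t\ge0$ and tends to $y(p_0)=0$. Thus
\[
V\cap O'\subset\{y=0\}\subset Gp_0\subset V.
\]
So $V$ coincides near $p_0$ with the submanifold $\{y=0\}$. The flow carries every point of $V$ into $O'$, which proves that $V=Gp_0$. By homogeneity, $V$ is a submanifold of dimension $r$ near each of its points. The orbit maps have rank $r$, so they are submersions onto $V$.
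\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Take $\alpha=a$ in Lemma \ref{lem:power}. Since $K\le(2/a)^{n^2}$, condition \eqref{eq:weak} implies $1-b\le K^{-26n^{14}}$, and \eqref{eq:piece} holds. The flow of $X$ fixes $p_0$ and $e^X$ is a contraction, so Lemma \ref{lem:orbit} applies.

If $r=d$, then $V=\R^d$. Otherwise, $V$ is defined by the minors of order $r+1$ of a matrix whose entries are affine functions of $x$. In both cases, $V$ is the zero set of a family of polynomials of degree at most $d$. Since $f_i(V)=V$, Lemma \ref{lem:compare} gives $A\subset V$.

The set $Up\subset A$ is a neighborhood of $p$ in $V$. A polynomial that vanishes on $A$ thus vanishes on an open subset of the connected analytic manifold $V$, and hence on all of $V$. This proves that $Z=V$, and that $A$ has nonempty interior in $Z$. Every point of $A$ belongs to sets $g(A)\subset A$ of arbitrarily small diameter, where $g$ is a composition of the $f_i$. As $g$ is a homeomorphism of $Z$, the relative interior of $A$ is dense in $A$.

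Finally, if no nonzero polynomial of degree at most $d$ vanishes on $A$, then $V=\R^d$, so $A$ has nonempty interior. The converse is obvious.
\end{proof}

\begin{remark}
Under \eqref{eq:weak}, the Hausdorff dimension of $A$ is the integer $\dim Z$. When $Z=\R^d$, the open set $O=\Int(U)p$ satisfies $\overline O\subset\bigcup_{g\in\Sigma}g(O)$. This is the covering property of \cite{BCP16}, so the interior of $A$ survives $C^1$-small perturbations of the maps.
\end{remark}

\subsection{Criteria for interior points}
\Criteria*
\begin{proof}
By Theorem \ref{thm:affine}, it is enough to prove that $Z=\R^d$.

In case (i), place the origin at the fixed point of $f_i$, and let $E$ be the tangent space of $Z$ at $0$. It is invariant under $T_i$. Choose $\alpha>\max_j|\lambda_j|$ and $\beta<\min_j|\lambda_j|$ with $\alpha^2<\beta$. For $x\in Z$, the points $T_i^kx$ lie in $Z$ and have norm $O(\alpha^k)$, so their distance to $E$ is $O(\alpha^{2k})$. Applying $T_i^{-k}$, we get
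\[
\dist(x,E)=O(\beta^{-k}\alpha^{2k})\longrightarrow0.
\]
Thus $A\subset Z\subset E$. It follows that $E=\R^d$, so that $\dim Z=d$ and $Z=\R^d$.

In case (ii), let $\Gamma$ be the Zariski closure of the group generated by the $f_i$. It preserves $Z$. The translations in $\Gamma$ form an algebraic subgroup of $\R^d$, that is, a linear subspace. This subspace is invariant under the $T_i$. If it is $\R^d$, we are done, so suppose that it is $\{0\}$.

By Kolchin's theorem, the linear parts of the unipotent radical of $\Gamma$ fix a common nonzero vector. The vectors fixed by all of them form a subspace that is invariant under the $T_i$, and hence equal to $\R^d$. So the unipotent radical consists of translations, and is trivial. A real linear algebraic group with trivial unipotent radical is completely reducible \cite{Mos56}. Therefore the invariant subspace $\R^d\times\{0\}$ of $\R^{d+1}$ has an invariant complement, spanned by a vector $(x,1)$. Then $x$ is fixed by all the $f_i$, and $A=\{x\}$, a contradiction.
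\end{proof}

\TwoMaps*
\begin{proof}
Put $C=26(d+1)^{16}$, $k=4^C$, and $s_d=dk$. The hypothesis gives $a^k+b^k\ge1$. If $a\le1/2$, then
\[
1-b\le1-b^k\le a^k\le a^{2C}\le(a/2)^C.
\]
If $a>1/2$, we use $b^k\ge1/2$ to get $1-b\le-\log b\le1/k\le(a/2)^C$.
\end{proof}

\begin{remark}
Corollary \ref{cor:two} does not extend to three maps. In the plane, take $\lambda x$, $\lambda x+e_1$, and $rx+e_2$, with $\lambda\ge1/2$ and $0<r<1-\lambda$. The affinity dimension tends to infinity as $\lambda\to1$. The attractor contains horizontal segments at infinitely many heights, so it is Zariski dense. Its projection to the vertical axis is a null set, because $\lambda+r<1$.
\end{remark}

\section{Self-similar sets}
For similarities, we will show that the set $U$ contains all translations up to a definite length.

\SelfSimilar*
\begin{proof}
We use the normalization \eqref{eq:john}. In these coordinates, the $f_i$ are similarities for a second Euclidean norm, over which we have no control. Call a quantity \emph{moderate} if it is at most $(2/a)^C$ for some $C$ that depends only on $d$.

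Put $\rho=d^{-2d}/4$, and let $S$ and $K$ be as in Lemma \ref{lem:power}, with $\alpha=(a\rho^d)^d$. We first show that
\begin{equation}\label{eq:halfball}
\tfrac12B_2^d\subset\conv(Sp_0).
\end{equation}
Let $x\in A$, and choose a sequence $(i_k)$ with $x\in f_{i_1}\cdots f_{i_k}(A)$ for all $k$. Cut off $d$ consecutive blocks from this sequence, ending each block as soon as its similarity ratio is at most $\rho$. Each block has determinant at least $a\rho^d$ in absolute value, so their product $s$ belongs to $S$. The linear part of each block has norm at most $d$ in our coordinates. Lemma \ref{lem:bochi} gives $\|T_s\|\le d^{2d-1}\rho$. Both $x$ and $sp_0$ lie in $s(A)$, and therefore $|x-sp_0|\le2d\|T_s\|\le1/2$. Hence $B_2^d\subset\conv(Sp_0)+\frac12B_2^d$, and \eqref{eq:halfball} follows by comparing support functions.

Since $K$ is moderate, the hypothesis of Lemma \ref{lem:power} holds when $C_d$ is large enough. We may then use the notation of Section \ref{sec:covering}, in which $R$ and $M$ are moderate. Let $J$ be the linear part of $Y$. The eigenvalues of $e^{\eta J}$ have equal moduli, so those of $J$ have a common real part $-\kappa$. As $d\kappa=-\tr Y\ge-\tr X$, the number $1/\kappa$ is positive and moderate.

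Identify $\R^d$ with the space of constant vector fields, and put $\mathfrak t=\g\cap\R^d$. On constant fields, $\ad(Y)$ acts as $J$ and $\Ad(s)$ acts as $T_s$, so these matrices preserve $\mathfrak t$. On the fields that vanish at $p_0$, the eigenvalues of $\ad(Y)$ are differences of eigenvalues of $J$. They are purely imaginary, of modulus at most $2$. Let $\chi$ be the characteristic polynomial of $\ad(Y)$ on this last space, which has dimension $d^2$. Writing $W\in\g$ as $(W-W(p_0))+W(p_0)$, we find
\[
\chi(\ad(Y))W=\chi(J)W(p_0)\in\mathfrak t.
\]
By Lemma \ref{lem:norm}(a), $\|\chi(\ad(Y))\|_*\le(2R+2)^{d^2}$. The eigenvalues of $\chi(J)$ have modulus at least $\kappa^{d^2}$, and those of $J$ have modulus at least $\kappa$. By Lemma \ref{lem:inverse}, the restrictions of $\chi(J)^{-1}$ and $J^{-1}$ to $\mathfrak t$ have moderate norms. In particular, $W\mapsto W(p_0)$ maps $\g$ into $\mathfrak t$, and has moderate norm for $\|\cdot\|_*$.

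Now take $s\in S$ and $W=\Ad(s)^{-1}Y$. By \eqref{eq:push}, we have $T_sW(p_0)=Y(sp_0)=J(sp_0-p_0)$. Thus
\[
sp_0-p_0=J^{-1}T_sW(p_0)
\]
belongs to $\mathfrak t$ and has moderate norm. Taking convex combinations and differences, we deduce from \eqref{eq:halfball} that $B_2^d\subset\mathfrak t$, and that $\|v\|_*\le M'$ for all $v\in B_2^d$, with $M'$ moderate. By Lemma \ref{lem:lift}, $U$ contains every translation of length at most $\delta=M^{-4}/M'$. Finally, \eqref{eq:piece} and \eqref{eq:john} give
\[
A\supset p+\delta B_2^d\supset p+\frac\delta d\conv(A).
\]
Since $d/\delta$ is moderate, the theorem follows after increasing $C_d$.
\end{proof}

\Families*
\begin{proof}
For $t\ge t_0/2$, the system $F_t$ satisfies
\[
a\ge\Bigl(\frac{\min_ir_i}{2\max_ir_i}\Bigr)^d,\qquad b=(t/t_0)^d.
\]
So Theorem \ref{thm:similar} applies for $t>\theta t_0$, with $\theta$ as stated, and $A_t$ has nonempty interior in its affine hull. By Lemma \ref{lem:compare}, this affine hull is the smallest nonempty affine subspace that is invariant under $F_t$.
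\end{proof}

\begin{remark}\label{rem:example}
Here is a case that can be checked directly. Let $f(z)=itz$ and $g(z)=rz+1$ on $\mathbb C$, with $0<r,t<1$. The attractor $A$ is a null set if $1-t^2>r^2$. We claim that it contains a rectangle if $1-t\le r^2/50$.

Let $l$ be the least integer with $t^{4l}\le1/2$, and put $\rho=rt^{4l+1}>rt^5/2$. For any $j_0,j_1,\ldots\in\{0,\dots,l\}$, the exponents $n_k=k(4l+1)+4j_k$ are increasing. The infinite word $f^{n_0}gf^{n_1-n_0}g\cdots$ codes the point
\[
\sum_{k\ge0}r^k(it)^{n_k}=\sum_{k\ge0}(i\rho)^kt^{4j_k}.
\]
Hence $A\supset E+i\rho E$, where $E\subset\R$ is the attractor of the maps $-\rho^2x+t^{4j}$, $0\le j\le l$. The interval $\conv(E)$ has length at least $1/2$, so its images have length at least $\rho^2/2\ge r^2/10$. Consecutive images are shifted by at most $4(1-t)<r^2/10$. They therefore cover $\conv(E)$, and $E$ is an interval. In this example, the threshold for $1-b$ is of order exactly $a$. We do not know whether this is so for every Zariski dense pair of maps in a fixed dimension.
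\end{remark}

\section{Limit sets}
We use the following classical facts on the group $H$ and its flag variety $\mathcal F$. The existence of loxodromic elements is a theorem of Benoist and Labourie \cite{BL93}; see \cite[Chapter 6]{BQ16} for all the statements.

\begin{fact}\label{fact:lox}
The Zariski closure of a subsemigroup of $H$ is a group. Every Zariski dense subsemigroup of $H$ contains a loxodromic element $\gamma$. For such an element, there exist $\gamma^+\in\mathcal F$ and a nonempty Zariski open set $\Omega\subset\mathcal F$ such that $\gamma^kx\to\gamma^+$ as $k\to\infty$, uniformly on compact subsets of $\Omega$.
\end{fact}

\LimitSets*
\begin{proof}
Apply Theorem \ref{thm:covering}. By Zariski density, $\g$ is a nonzero ideal of $\mathfrak h$. Thus $\g=\mathfrak h$, and $U$ is a neighborhood of $I$ in $H$.

Let $\Gamma$ be the semigroup generated by the elements $hs$, $s\in S\cup\{I\}$. Its Zariski closure is a group containing $S$, so $\Gamma$ is Zariski dense. Take $\gamma\in\Gamma$, $\gamma^+$, and $\Omega$ as in Fact \ref{fact:lox}. Iterating the covering relation gives $U\gamma^k\subset S^+U$ for every $k\ge1$.

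Fix $u\in U$, and write $u\gamma^k=w_kv_k$ with $w_k\in S^+$ and $v_k\in U$. Along a subsequence, $v_k$ converges to some $v\in U$. Let $x_0\in\Lambda$. The set $\{g\in H:v^{-1}gx_0\in\Omega\}$ is nonempty and Zariski open, so it meets $S^+$. This provides $x\in\Lambda$ with $v^{-1}x\in\Omega$. Along the same subsequence,
\[
w_kx=u\gamma^kv_k^{-1}x\longrightarrow u\gamma^+.
\]
Since $w_kx\in\Lambda$ and $\Lambda$ is closed, we get $u\gamma^+\in\Lambda$. Therefore $\Lambda$ contains $U\gamma^+$, which is a neighborhood of $\gamma^+$.
\end{proof}

\begin{remark}\label{rem:positive}
One cannot conclude that $\Lambda=\mathcal F$, nor that $S^+$ is nondiscrete. For every $\varepsilon>0$, the matrices
\[
\begin{pmatrix}1&\varepsilon\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\varepsilon&1\end{pmatrix}
\]
generate a Zariski dense subsemigroup of $\mathrm{SL}_2(\R)$ that preserves the positive quadrant. It is discrete, since each additional letter increases the sum of the entries by at least $\varepsilon$.
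\end{remark}

\begin{thebibliography}{99}

\bibitem{Bak17} S.~Baker, \emph{Digit frequencies and self-affine sets with non-empty interior}, arXiv:1701.06773.

\bibitem{Ben97} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. \textbf{7} (1997), 1--47. English translation by I.~Smilga, arXiv:1811.06009.

\bibitem{BL93} Y.~Benoist and F.~Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. \textbf{111} (1993), 285--308.

\bibitem{BQ16} Y.~Benoist and J.-F.~Quint, \emph{Random walks on reductive groups}, Springer, 2016.

\bibitem{BCP16} P.~Berger, S.~Crovisier, and E.~Pujals, \emph{Iterated functions systems, blenders and parablenders}, arXiv:1603.01241.

\bibitem{Boc03} J.~Bochi, \emph{Inequalities for numerical invariants of sets of matrices}, Linear Algebra Appl. \textbf{368} (2003), 71--81.

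\bibitem{BG03} E.~Breuillard and T.~Gelander, \emph{On dense free subgroups of Lie groups}, J. Algebra \textbf{261} (2003), 448--467.

\bibitem{CPS26} D.~Cheong, T.~Pham, and C.-Y.~Shen, \emph{Packing sets by rigid motions and similarities}, arXiv:2611.15402.

\bibitem{DJK14} K.~Dajani, K.~Jiang, and T.~Kempton, \emph{Self-affine sets with positive Lebesgue measure}, Indag. Math. \textbf{25} (2014), 774--784.

\bibitem{DK88} Z.~Dar\'oczy and I.~K\'atai, \emph{Generalized number systems in the complex plane}, Acta Math. Hungar. \textbf{51} (1988), 409--416.

\bibitem{Fal88} K.~J.~Falconer, \emph{The Hausdorff dimension of self-affine fractals}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 339--350.

\bibitem{FF22} D.-J.~Feng and Z.~Feng, \emph{Typical self-affine sets with non-empty interior}, arXiv:2209.09126.

\bibitem{FK18} D.-J.~Feng and A.~K\"aenm\"aki, \emph{Self-affine sets in analytic curves and algebraic surfaces}, arXiv:1612.07136.

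\bibitem{HS15} K.~G.~Hare and N.~Sidorov, \emph{Multidimensional self-affine sets: non-empty interior and the set of uniqueness}, Studia Math. \textbf{229} (2015), 223--232.

\bibitem{HS16} K.~G.~Hare and N.~Sidorov, \emph{Two-dimensional self-affine sets with interior points, and the set of uniqueness}, Nonlinearity \textbf{29} (2016), 1--26.

\bibitem{HS21} K.~G.~Hare and N.~Sidorov, \emph{On a family of self-affine IFS whose attractors have a non-fractal top}, arXiv:2101.01798.

\bibitem{Hut81} J.~E.~Hutchinson, \emph{Fractals and self-similarity}, Indiana Univ. Math. J. \textbf{30} (1981), 713--747.

\bibitem{Kre74} A.~J.~Krener, \emph{A generalization of Chow's theorem and the bang-bang theorem to nonlinear control problems}, SIAM J. Control \textbf{12} (1974), 43--52.

\bibitem{Mos56} G.~D.~Mostow, \emph{Fully reducible subgroups of algebraic groups}, Amer. J. Math. \textbf{78} (1956), 200--221.

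\bibitem{NSW85} A.~Nagel, E.~M.~Stein, and S.~Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. \textbf{155} (1985), 103--147.

\bibitem{NP12} M.~Nassiri and E.~R.~Pujals, \emph{Robust transitivity in Hamiltonian dynamics}, arXiv:1108.6012.

\bibitem{Rag72} M.~S.~Raghunathan, \emph{Discrete subgroups of Lie groups}, Springer, 1972.

\bibitem{Shm06} P.~Shmerkin, \emph{Overlapping self-affine sets}, Indiana Univ. Math. J. \textbf{55} (2006), 1291--1331.

\bibitem{Sta69} R.~M.~Starr, \emph{Quasi-equilibria in markets with non-convex preferences}, Econometrica \textbf{37} (1969), 25--38.

\bibitem{Vin20} A.~Vince, \emph{Thresholds for one-parameter families of affine iterated function systems}, Nonlinearity \textbf{33} (2020), 6541--6563; arXiv:1912.03220.

\end{thebibliography}

\end{document}
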